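\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\tilde p}
\newcommand{\tq}{\tilde\theta}

\begin{document}

\title[Sharp maximal inequalities and Fourier decay]{Sharp planar maximal inequalities and the decay of Fourier transforms of measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $L^2$ decay rate of Fourier transforms of $\alpha$-dimensional measures over the paraboloid in $\R^3$ is shown to be $(\alpha+2)/3$ in the remaining range $1<\alpha<2$. This gives the optimal exponent in the planar Schr\"odinger maximal inequality over fractals. It also shows that the largest dimension of a divergence set for data in $H^s(\R^2)$ is $4-6s$ when $1/3\le s\le 1/2$.

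In $\R^{n+1}$, the lower bound $(n+\alpha)/3$ is proved for the paraboloid and the sphere. For every $n\geq 2$ this improves the bounds of Mattila and of Du and Zhang on an interval of $\alpha$. The proof combines decoupling for the parabola with an incidence inequality for tubes, which is derived from the planar Furstenberg set theorem.
\end{abstract}
\maketitle

\section{Introduction}

Let $S\subseteq\R^{n+1}$ be the truncated paraboloid $\mathbb P^n$ or the unit sphere $\mathbb S^n$. For a finite Borel measure $\nu$, put $c_\alpha(\nu)=\sup_{z,r}r^{-\alpha}\nu(B(z,r))$. For $0<\alpha\le n+1$, the decay rate $\beta(\alpha,S)$ is the supremum of those $\beta$ for which
\[ \int_S|\widehat\nu(R\xi)|^2\,d\mathcal H^n(\xi)\le C_\beta\, c_\alpha(\nu)\|\nu\|R^{-\beta} \]
whenever $R\ge1$ and $\nu$ is supported in the unit ball. Write $s_n(\alpha)=\frac12(n-\beta(\alpha,\mathbb P^n))$. For $0<\alpha\le n$, write $s_n^{\max}(\alpha)$ for the infimum of those $s$ for which
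\[ \int\sup_{0<t<1}|e^{it\Delta}f|\,d\mu\le C_s\,(c_\alpha(\mu)\|\mu\|)^{1/2}R^s\|f\|_2 \]
whenever $R\geq 1$, $\supp\widehat f\subseteq B(0,R)$, and $\mu$ is supported in the unit ball of $\R^n$. Finally, let $\mathcal D_n(s)$ be the supremum, over $f\in H^s(\R^n)$, of the Hausdorff dimension of the set where $e^{it\Delta}f\not\to f$ as $t\to0$.

Harris \cite[Theorem~1.1]{H} proved that $s_n(\alpha)=s_n^{\max}(\alpha)$ for $0<\alpha\le n$. (His definitions use energies, which give the same exponents.) For $n\ge2$, the common value was not known at any $\alpha\in(n/2,n)$. The following theorem finds it when $n=2$, and lowers the upper bound for it in every dimension.

\begin{theorem}\label{main} Let $n\ge2$.
\begin{enumerate}[(i)]
\item If $n/2\le\alpha\le n+1$ and $S$ is $\mathbb P^n$ or $\mathbb S^n$, then $\beta(\alpha,S)\ge\frac{n+\alpha}{3}$.
\item If $n/2\le\alpha\le n$, then $s_n(\alpha)=s_n^{\max}(\alpha)\le\frac{2n-\alpha}{6}$. If $n/6<s\le n/4$, then $\mathcal D_n(s)\le 2n-6s$.
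\item (Sharpness in the plane) For $1\le\alpha\le2$ and $1/3\le s\le1/2$,
\[ \beta(\alpha,\mathbb P^2)=\frac{\alpha+2}{3},\qquad s_2(\alpha)=s_2^{\max}(\alpha)=\frac{4-\alpha}{6},\qquad \mathcal D_2(s)=4-6s. \]
\end{enumerate}
\end{theorem}

\begin{remark} It was already known that $\beta(\alpha,\mathbb P^2)=\alpha$ for $\alpha\le1$, that $\beta(\alpha,\mathbb P^2)=2\alpha/3$ for $2\le\alpha<3$ (see \cite{Du}), and that $\mathcal D_2(s)=2-2s$ for $1/2\le s\le1$ \cite{BBCR}. Part (iii) therefore fills the last gap in each of these problems.
\end{remark}

For $n=1$ the decay rates were found by Mattila \cite{M} and Wolff \cite{W99}. For $n\ge2$ and $\alpha\ge n/2$, the best previous bound was
\[ \beta(\alpha,S)\ge\max\Big\{\frac n2,\frac{n\alpha}{n+1}\Big\}. \]
The first term is from \cite{M}, and the second is from Du and Zhang \cite{DZ}; see also \cite{DGL,DGOWWZ} for $n=2$. Part (i) is stronger when $\frac n2<\alpha<\frac{n(n+1)}{2n-1}$. Part (ii) improves the bound $\mathcal D_n(s)\le n+1-\frac{2(n+1)s}{n}$ of \cite{DZ} when $\frac{n(n-1)}{2(2n-1)}<s<\frac n4$. The examples needed for (iii) are due to Du \cite{Du} and to Luc\`a and Ponce-Vanegas \cite{LPV}; what is new is the matching estimate. For $n\ge3$, and for the sphere, a gap remains between (i) and the known examples \cite{Du,EPV}.

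Theorem~\ref{main} follows from a weighted inequality. Let $\phi$ be smooth near $[0,1]^n$ with positive definite Hessian, and let
\[ Ef(x,t)=\int_{[0,1]^n}e^{i(\langle x,\xi\rangle+t\phi(\xi))}f(\xi)\,d\xi. \]

\begin{theorem}\label{weighted} Let $n\ge2$, $\alpha\ge n/2$ and $\eps>0$. If $\mu$ is a measure on $\R^{n+1}$ with $\mu(B(z,r))\le r^\alpha$ for all $z$ and all $r\ge1$, then for all $R\geq 1$,
\[ \int_{B(0,R)}|Ef|^2\,d\mu\le C_{\alpha,\phi,\eps}R^{\frac{2\alpha-n}{3}+\eps}\|f\|_2^2. \]
\end{theorem}

The idea of the proof is as follows. Suppose that the left side is as large as $R^\rho\|f\|_2^2$. At a suitable scale the wave packets form a family $\mathbb T$ of $\delta$-tubes, and on each tube the solution is large on a set of dimension at least $\rho$. If $M$ tubes pass through a typical such point, then two points determine a tube and so $M^2\lesssim|\mathbb T|$. This only recovers Mattila's bound, and the aim is to improve it by a factor $\delta^\rho$. Section~\ref{incsec} shows that, apart from an initial range of scales where all the tubes through a point are parallel, the improvement can fail only if the tubes crowd into thin two-dimensional planks. Section~\ref{schsec} shows that in such planks, decoupling for the parabola \cite{BD} supplies exactly the missing factor.

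Several ingredients come from earlier work. The main input is the Furstenberg set theorem of Ren and Wang \cite{RW}. Wang and Wu \cite{WW} combined that theorem with decoupling and a hairbrush argument in their work on the restriction problem, and Cs\"ornyei and Stull \cite{CS} lifted it to higher dimensions by projecting and slicing. Lemma~\ref{brush} is a form of Wolff's hairbrush argument \cite{W95}. The bootstrapping of radial projections in Case~2b below is that of Orponen, Shmerkin and Wang \cite{OSW}. Extremal planks play a central role in \cite{WZ}, and decompositions of a branching function in \cite{OS,RW}. The iteration in Section~\ref{schsec} is modelled on \cite{DZ,GIOW}.

\section{Proof of the incidence inequality}\label{incsec}

In this section $\delta\to0$ along a sequence, and every object depends on $\delta$. A \emph{variable} is a random variable with $\delta^{-O(1)}$ possible values. A \emph{refinement} consists of passing to a subsequence, possibly adjoining new variables, and replacing the law of the old ones by a law at most $\delta^{-o(1)}$ times as large. Conditioning on an event of probability $\delta^{o(1)}$ is an example.

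A variable $Z$ is \emph{flat} if, for some number $h(Z)$, it has at most $\delta^{-h(Z)-o(1)}$ values, each of probability at most $\delta^{h(Z)-o(1)}$. Then $h(Z)$ is the limit of the Shannon entropy of $Z$ divided by $\log(1/\delta)$. Refinements affect neither flatness nor $h(Z)$. By dyadic pigeonholing and a diagonal argument, any countable family of variables is flat after a refinement. \emph{Whenever variables are introduced, all finite tuples of these and the earlier variables will be made flat.} Conditional entropy $h(Z\mid C)$ and mutual information $I(Z;Z'\mid C)$ are defined from $h$ by the usual formulas, and they obey the Shannon inequalities.

If $y$ is a random point, or a random line in the plane, then $y_w$ denotes the cell containing $y$ in a dyadic grid of mesh $\sim\delta^w$. All coordinates will be bounded by $\delta^{-o(1)}$. Hence the choice of grid is immaterial, entropies are Lipschitz in $w$, and flatness for rational $w$ implies flatness for all $w$. Three facts will be used repeatedly.

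\begin{enumerate}[(F1)]
\item Say that $C$ \emph{determines} $Z$ if $h(Z\mid C)=0$. This holds if each value of $C$ allows only $\delta^{-o(1)}$ values of $Z$. If it holds, then $Z$ is a function of $C$ after a refinement: keep the most likely value of $Z$ for each value of $C$, and use Jensen's inequality.
\item A \emph{copy of $Z$ over $C$} is a variable $Z'$ such that $(Z',C)$ has the law of $(Z,C)$ and, given $C$, $Z'$ is independent of all earlier variables $Y$. The relation $I(Z';Y\mid C)=0$ survives refinement. Indeed, conditional mutual information is at most the relative entropy with respect to any law under which the conditional independence holds.
\item By repeatedly deleting rare values, at a total cost of probability $o(1)$, it may be assumed that every value of every variable $Z$ in use has probability $\delta^{h(Z)+o(1)}$. Conditional probabilities are then $\delta^{h(Z\mid C)+o(1)}$. In particular, suppose $h(y_{a+w}\mid C)>0$ for all $w>0$, and let $y'$ be a copy of $y$ over $C$. Then $|y-y'|\ge\delta^{a+o(1)}$ with probability $1-o(1)$, and this event will always be imposed.
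\end{enumerate}

A $(\Delta,d,A)$-set is a set of dyadic $\Delta$-squares, or dyadic $\Delta$-tubes, of which a proportion at most $Ar^d$ lies in any $r$-ball, for $r\ge\Delta$. For tubes the balls are taken in slope-intercept space.

\begin{theorem}[{\cite[Theorem~4.1]{RW}}]\label{RW} Let $0<\kappa\le1$, $0<d\le2$ and $\eps>0$. There is $\eps'>0$ such that the following holds for small $\Delta$. Let $\mathcal P$ be a $(\Delta,d,\Delta^{-\eps'})$-set of squares in $[0,1)^2$. For each $q\in\mathcal P$, let $\mathcal T(q)$ be a $(\Delta,\kappa,\Delta^{-\eps'})$-set of $\sim M$ tubes meeting $q$. Then
\[ \Big|\bigcup_q\mathcal T(q)\Big|\gtrsim M\Delta^{\eps-\min\{d,(d+\kappa)/2,1\}}. \]
\end{theorem}

\begin{lemma}\label{planar} Let $z$ be a random point and $\lambda$ a random line in $\R^2$, with $\dist(z,\lambda)\le\delta^{\eta-o(1)}$. Suppose that $h(\lambda_w\mid z_\eta,C)>0$ for all $w>0$.
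\begin{enumerate}[(i)]
\item $h(z_\eta\mid C)\le2I(z_\eta;\lambda_\eta\mid C)$.
\item If $d,\kappa\ge0$, and $h(z_w\mid C)\ge dw$ and $h(\lambda_w\mid z_\eta,C)\ge\kappa w$ for all $w\le\eta$, then $I(z_\eta;\lambda_\eta\mid C)\ge\min\{d,\frac{d+\kappa}2,1\}\eta$.
\end{enumerate}
By duality, the lemma also holds with the roles of $z$ and $\lambda$ exchanged.
\end{lemma}

\begin{proof} Let $\lambda'$ be a copy of $\lambda$ over $(z_\eta,C)$. By (F3) the two lines are $\delta^{o(1)}$ apart. Both pass within $\delta^{\eta-o(1)}$ of $z$, so $(\lambda_\eta,\lambda'_\eta)$ determines $z_\eta$. By conditional independence,
\[ h(z_\eta\mid C)=I(z_\eta;\lambda_\eta,\lambda_\eta'\mid C)\le2I(z_\eta;\lambda_\eta\mid C). \]
This proves (i), and also (ii) when $d\kappa=0$.

For the rest of (ii), move $z$ onto $\lambda$, which changes none of the entropies involved. Refine so that $z$ lies in one unit square and, after permuting the axes, $\lambda$ has slope in $[-1,1]$. Let $\Delta\sim\delta^\eta$ and fix a value of $C$. By (F3), the values of $z_\eta$ form a $(\Delta,d,\Delta^{-o(1)})$-set. For each of them, the values of $\lambda_\eta$ form a $(\Delta,\kappa,\Delta^{-o(1)})$-set of size $\delta^{-h(\lambda_\eta\mid z_\eta,C)+o(1)}$. There are $\delta^{-h(\lambda_\eta\mid C)+o(1)}$ tubes in all. Pigeonhole the sizes and apply Theorem~\ref{RW}.
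\end{proof}

The next lemma is Kaufman's proof \cite{K} of the Marstrand projection theorem, in the present notation.

\begin{lemma}\label{proj} Let $y$ be a random point in $\R^k$, let $1\le l\le k$, and let $C$ range over countably many variables. There is a non-random orthogonal projection $P$ of rank $l$ such that, for all $C$ and $w$,
\[ h((Py)_w\mid C)\ge\min_{0\le w'\le w}\{h(y_{w'}\mid C)+l(w-w')\}. \]
\end{lemma}

\begin{proof} Call the right side $\Xi$, and let $y'$ be a copy of $y$ over $C$. By (F3), the event $|y-y'|\le\delta^{w'}$ has probability at most $\delta^{h(y_{w'}\mid C)-o(1)}$. For a fixed vector $v$ and a uniformly random $P$, the event $|Pv|\lesssim\delta^w$ has probability $\lesssim(\delta^w/|v|)^l$. Summing over dyadic distances, the probability that $(Py)_w=(Py')_w$ has mean at most $\delta^{\Xi-o(1)}$ over $P$. By Markov's inequality, one $P$ satisfies such a bound for all $C$ and all rational $w$. This collision probability is at least $\delta^{h((Py)_w\mid C)+o(1)}$, whichever refinement is used to flatten the new variables.
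\end{proof}

Identify $L=(p,\theta)\in\R^n\times\R^n$ with the line $\{(p+t\theta,t):t\in\R\}$. For the rest of the section, $0<\rho<1$, and $L$ and $X=(x,t)$ are variables with coordinates bounded by $\delta^{-o(1)}$ such that
\begin{equation}\label{frost}
|x-p-t\theta|\le\delta^{1-o(1)},\qquad h(t_w\mid L)\ge\rho w\quad(0\le w\le1).
\end{equation}
Note that $(X,\theta_w)$ determines $L_w$ for $w\le 1$.

Let $0\le a_1\le\dots\le a_n\le1$. A \emph{plank of shape $(a_1,\dots,a_n)$} is a function $W$ of $L$, each value of which comes with a line $(p^W,\theta^W)$ and an orthonormal basis $e_1,\dots,e_n$ such that
\[ |\langle p-p^W,e_i\rangle|+|\langle\theta-\theta^W,e_i\rangle|\le\delta^{a_i-o(1)}\qquad(1\le i\le n). \]
Its \emph{depth} is $a_1$. For $b\le1$, the pair $(W,L_b)$ is a plank of shape $(\max\{a_i,b\})_i$.

\begin{proposition}\label{incidence} Assume \eqref{frost}, and let $\eps>0$. Let $j_0$ be the largest number in $[0,1]$ with $h(\theta_{j_0}\mid X)=0$. After a refinement, there are $j\in[j_0,1]$ and a plank $W$ of shape $(j,1,\dots,1)$ such that
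\[ I(X;L)\ge h(W\mid X)+h(L_{j_0})+\rho(j-j_0)+1-j-2\eps. \]
\end{proposition}

For a plank $W$, put
\[ G(W)=h(W)-2h(W\mid X)=I(X;W)-h(W\mid X). \]
This measures the gain over the bound $M^2\lesssim|\mathbb T|$. A plank of depth $a$ is \emph{broad} if $a<1$ and $h(\theta_{a+w}\mid X,W)>0$ for all $w>0$.

Given a broad plank $W$, let $X'=(x',t')$ be a copy of $X$ over $L$, and then let $L'=(p',\theta')$ be a copy of $L$ over $(X',W)$. Thus $L$ passes through $X$ and $X'$, and $L'$ passes through $X'$. By (F3),
\begin{equation}\label{sep} |t-t'|\ge\delta^{o(1)},\qquad|\theta-\theta'|\ge\delta^{a+o(1)}. \end{equation}
A prime on a function of $L$ will denote the same function of $L'$.

\begin{lemma}\label{brush} Let $W$ be broad of depth $a$. Let $V$ be a plank of depth $b\ge a$ such that $W$ is a function of $V$. Then
\begin{equation}\label{brush1} G(V)\ge G(W)+\rho(b-a)-h(V\mid V',X). \end{equation}
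In particular,
\begin{equation}\label{brush2} I(X;V)-h(W\mid X)\ge G(W)+\rho(b-a). \end{equation}
\end{lemma}

\begin{proof} The planks $V$ and $V'$ locate $L$ and $L'$ to within $\delta^{b-o(1)}$. Both lines pass within $\delta^{1-o(1)}$ of $X'$, so by \eqref{sep} the pair $(V,V')$ determines $t'_{b-a}$. Hence
\begin{align*}
h(V\mid W)+h(V\mid V',X)&\ge h(V,t'_{b-a},V'\mid X,W)\\
&\ge h(V\mid X,W)+h(t'_{b-a}\mid L,X)+h(V'\mid X',L,X)\\
&\ge 2h(V\mid X,W)+\rho(b-a).
\end{align*}
This is \eqref{brush1}. The bound $h(V\mid V',X)\le h(V\mid W,X)$ gives \eqref{brush2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{incidence}] Put $\gamma(b)=h(L_{j_0})+(\rho-\eps)(b-j_0)$. Call a plank $W$ of depth $a\ge j_0$ \emph{good} if
\begin{equation}\label{good} I(X;W,L_b)-h(W\mid X)\ge\gamma(b)\qquad(a\le b\le1). \end{equation}
Taking $b=a$ shows that a good plank has $G(W)\ge\gamma(a)$. Conversely, by \eqref{brush2}, a broad plank of depth $a\geq j_0$ with $G(W)\ge\gamma(a)$ is good. The plank $L_{j_0}$ is good, since $G(L_{j_0})=\gamma(j_0)$ and it is broad unless $j_0=1$.

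Among all refinements and all good planks on them, choose one maximising $a_1+\dots+a_n$. To see that the maximum is attained, take a maximising sequence along which the shapes and the countably many entropies in \eqref{good} with $b$ rational converge. From its $r$-th member take one value of $\delta$, so small that the errors in the refinement, the shape and the first $r$ flatness conditions are below $1/r$. This defines a refinement and a plank of the limiting shape, and \eqref{good} passes to the limit.

Let $W$ be the maximiser and $a$ its depth. If $a=1$, then \eqref{good} proves the proposition with $j=1$, so assume $a<1$. Then $W$ is broad. Otherwise $(X,W)$ would determine $L_{a+w}$ for some small $w>0$, and $(W,L_{a+w})$ would be good, contrary to maximality.

Let $k$ be the number of indices with $a_i<1$, and let $\eta_0=1-a_k$. Define vectors in $\R^k$ by
\[ \tp=(\delta^{-a_i}\langle p-p^W,e_i\rangle)_{i\le k},\qquad\tq=(\delta^{-a_i}\langle\theta-\theta^W,e_i\rangle)_{i\le k}, \]
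and $y=(\delta^{-a_i}\langle x-p^W-t\theta^W,e_i\rangle)_{i\le k}$. Then $y$ is a function of $(X,W)$, and
\begin{equation}\label{resc} |y-\tp-t\tq|\le\delta^{\eta_0-o(1)}. \end{equation}

\medskip\noindent\emph{Step 1: proof that $k=1$.} Suppose that $k\ge2$. Maximality has the following consequence.

\begin{enumerate}
\item[$(*)$] Let $0<\eta\le\eta_0$. Let $W^+$ be a function of $L$ whose value specifies $W$, a unit vector $v\in\R^k$, and the numbers $\langle v,\tp\rangle$ and $\langle v,\tq\rangle$ to within $\delta^{\eta-o(1)}$. Then it is impossible that both $G(W^+)\ge G(W)$ and $h(\theta_{a+w}\mid X,W^+)>0$ for all $w>0$.
\end{enumerate}

Indeed, intersect the box with sides $\delta^{a_i}$ with the slab corresponding to $|\langle v,\cdot\rangle|\le\delta^\eta$. The resulting symmetric convex body contains a ball of radius $\sim\delta$, and its volume is $\sim\delta^\eta$ times that of the box. By John's theorem and a refinement, $W^+$ is a plank of depth at least $a$ whose exponents sum to $a_1+\dots+a_n+\eta$. If both conditions held, it would be broad of depth $a$, and hence good. This proves $(*)$.

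Put $F(w)=h(\tq_w\mid X,W)$ and $d=\liminf_{w\to0^+}F(w)/w$.

\medskip\noindent\emph{Case 1: $d>1$.} Choose $d'>1$ and $0<\eta\le\eta_0$ with $F(w)\ge d'w$ for $w\le\eta$. Apply Lemma~\ref{proj} to $\tq$, with $l=1$ and the variables $C_w=(X,W,\theta_{a+w})$ for rational $w>0$. Let $\ell$ be the planar line with intercept $P\tp$ and slope $P\tq$, and put $W^+=(W,\ell_\eta)$.

Let $\chi=h(\theta_{a+w}\mid X,W)$, which is positive. Since $h(\tq_{w'}\mid C_w)\ge\max\{0,d'w'-\chi\}$ for $w'\le\eta$, the lemma gives $h((P\tq)_\eta\mid C_w)\ge\eta-\chi/d'$. By \eqref{resc}, $h(W^+\mid X,W)=h((P\tq)_\eta\mid X,W)\le\eta$. The chain rule therefore gives
\[ h(\theta_{a+w}\mid X,W^+)\ge\chi-\chi/d'>0. \]
Next apply the dual form of Lemma~\ref{planar}(i) to $\ell$ and the point $(t,Py)$, with $C=W$. Its hypothesis holds by \eqref{frost}. It gives $h(\ell_\eta\mid W)\le2I(X;\ell_\eta\mid W)$, which says that $G(W^+)\ge G(W)$. This contradicts $(*)$.

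\medskip\noindent\emph{Case 2: $d\le1$.} For $0<\eta\le\eta_0$, the variable $V=(W,\tp_\eta,\tq_\eta)$ is a plank of depth $a+\eta$. It suffices to find $\eta$ with
\begin{equation}\label{aim} h(V\mid V',X)\le\eps\eta. \end{equation}
To see this, let $b\ge a+\eta$ and $U=(V,L_b)$. Then $h(U\mid U',X)\le\eps\eta+h(U\mid V,X)$, so \eqref{brush1} gives
\[ I(X;U)-h(V\mid X)=G(U)+h(U\mid V,X)\ge G(W)+\rho(b-a)-\eps\eta\ge\gamma(b). \]
Thus $V$ would be good, contrary to maximality.

By \eqref{resc}, $h(V\mid V',X)\le h(V\mid W,X)=F(\eta)$. This gives \eqref{aim} if $d<\eps$. Otherwise put $d'=d-\eps/2\in(0,1)$. Lemma~\ref{proj} with $l=2$ gives a projection $P$ and $0<\eta_1\le\eta_0$ such that the planar point $z=P\tq$ satisfies
\begin{equation}\label{zfrost} h(z_w\mid X,W)\ge d'w\qquad(w\le\eta_1). \end{equation}
By (F3), $|z-z'|\ge\delta^{o(1)}$. Let $\lambda$ be the line through $z$ and $z'$. Since $L$ and $L'$ both pass through $X'$,
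\[ \tp'+t\tq'-y=(t-t')(\tq'-\tq)+O(\delta^{\eta_0-o(1)}). \]
Applying $P$ and using \eqref{sep} shows that $(V',X)$ determines the direction of $\lambda$ to within $\delta^{\eta-o(1)}$. It also determines $z'_\eta$, and hence $\lambda_\eta$. Therefore
\[ h(V\mid V',X)\le h(\tq_\eta\mid\lambda_\eta,X,W)\le F(\eta)-I(z_\eta;\lambda_\eta\mid X,W). \]
There are arbitrarily small $\eta$ with $F(\eta)\le(d'+\eps)\eta$. So \eqref{aim} will follow from
\begin{equation}\label{aim2} I(z_\eta;\lambda_\eta\mid X,W)\ge d'\eta\qquad\text{for all small }\eta. \end{equation}

\medskip\noindent\emph{Case 2a: on some refinement of $(X,L)$ there are $w_0>0$ and a planar line $\Lambda=\Lambda(X,W)$ with $\dist(z,\Lambda)\le\delta^{w_0-o(1)}$.} Pass to this refinement before making the copies $X'$ and $L'$.

Suppose that $h(\Lambda_w\mid L)=0$ for some $0<w\le\min\{w_0,\eta_0\}$. By (F1), $\Lambda_w$ may be taken to be a function of $L$. Let $v$ be a unit vector in the range of $P$ normal to the central line of the cell $\Lambda_w$, and put $W^+=(W,\Lambda_w,\langle v,\tp\rangle_w)$. The cell $\Lambda_w$ specifies $\langle v,\tq\rangle$ to within $\delta^{w-o(1)}$. So by \eqref{resc}, $(X,W)$ determines $W^+$. Both conditions in $(*)$ then hold, which is impossible.

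Thus $h(\Lambda_w\mid L)>0$ for all $w>0$. By (F3), the lines $\Lambda$ and $\Lambda(X',W)$ are $\delta^{o(1)}$ apart. Both pass within $\delta^{w_0-o(1)}$ of $z$. The second also passes that close to $z'$, so it is within $\delta^{w_0-o(1)}$ of $\lambda$. Hence $\Lambda$ and $\lambda$ are transversal, and $(X,W,\lambda_\eta)$ determines $z_\eta$ for $\eta\le w_0$. Now \eqref{aim2} follows from \eqref{zfrost}.

\medskip\noindent\emph{Case 2b: there is no such refinement.} Put $C=(X',W)$, so that $I(L;L'\mid C)=0$. First,
\begin{equation}\label{nondeg} h(\lambda_w\mid L,C)>0\quad\text{and}\quad h(\lambda_w\mid L',C)>0\qquad\text{for all }w>0. \end{equation}
Suppose for instance that $h(\lambda_w\mid L,C)=0$. Then $I(\lambda_w;L'\mid C)=0$, so by \eqref{zfrost} the dual form of Lemma~\ref{planar}(i) applies to $\lambda$ and $z'$. It gives $h(\lambda_w\mid C)=0$. By (F1), the pair $(X',L)$ then provides a refinement as in Case~2a. The other inequality is proved in the same way.

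Let $\kappa\ge0$ be the largest number such that both entropies in \eqref{nondeg} are at least $\kappa w$ for all $w\le\eta_1$. For such $w$, conditional independence and Lemma~\ref{planar}(ii) give
\[ h(\lambda_w\mid L',C)\ge I(z_w;\lambda_w\mid L',C)\ge I(z_w;\lambda_w\mid C)\ge\min\Big\{d',\frac{d'+\kappa}2\Big\}w. \]
The same holds with $L$ and $L'$ exchanged. So $\kappa\ge\min\{d',(d'+\kappa)/2\}$, which forces $\kappa\ge d'$. Consequently, for $w\le\eta\le\eta_1$,
\[ h(\lambda_w\mid z_\eta,X,W)\ge h(\lambda_w\mid L,X,X')=h(\lambda_w\mid L,C)\ge d'w. \]
One more application of Lemma~\ref{planar}(ii), conditioned on $(X,W)$, gives \eqref{aim2}. This completes Step~1.

\medskip\noindent\emph{Step 2: the planar problem.} Now $W$ has shape $(a,1,\dots,1)$. For $a\le b\le1$ put
\[ \Phi(b)=h(W,L_b\mid X),\qquad\Gamma(b)=I(X;W,L_b). \]
Suppose that $u>0$, $a\le b<b'\le1$, and $\Phi(b+w)-\Phi(b)\ge uw$ for all $w\le b'-b$. The claim is that
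\begin{equation}\label{mann} \Gamma(b')-\Gamma(b)\ge\min\{u+\rho,1\}(b'-b). \end{equation}
Define $\tp,\tq,y\in\R$ as before, but for the plank $C=(W,L_b)$, and let $\ell$ be the planar line with intercept $\tp$ and slope $\tq$. Given $C$, the variables $\ell_w$ and $L_{b+w}$ determine each other. Let $g\geq 0$ be the largest number with $I(X;\ell_w\mid C)\ge gw$ for all $w\le b'-b$. Then
\[ h(\ell_w\mid C)=I(X;\ell_w\mid C)+h(\ell_w\mid X,C)\ge(g+u)w. \]
By \eqref{frost}, the dual form of Lemma~\ref{planar}(ii) applies to $\ell$ and $(t,y)$, with $\kappa=\rho$, at every scale $\eta\le b'-b$. It gives $g\ge\min\{g+u,(g+u+\rho)/2,1\}$. Hence $g\ge\min\{u+\rho,1\}$, which proves \eqref{mann}.

Fix an integer $Q>1/\eps$. For $1\le i\le Q$, put $u_i=i(1-\rho)/Q$, and let $b_i$ minimise $\Phi(b)-u_ib$ on $[a,1]$. Then $b_1\le\dots\le b_Q=:j$. By minimality, \eqref{mann} applies from $b_i$ with $u=u_i$. Also
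\[ \Phi(b_1)-\Phi(a)\le\eps,\qquad\Phi(b_{i+1})-\Phi(b_i)\le u_{i+1}(b_{i+1}-b_i). \]
Since $\Phi(a)=h(W\mid X)$, \eqref{good} and \eqref{mann} give
\begin{align*}
\Gamma(b_1)&\ge\Phi(b_1)+\gamma(b_1)-\eps,\\
\Gamma(b_{i+1})-\Gamma(b_i)&\ge\Phi(b_{i+1})-\Phi(b_i)+(\rho-\eps)(b_{i+1}-b_i),\\
\Gamma(1)-\Gamma(j)&\ge1-j.
\end{align*}
Adding these gives $I(X;L)\ge\Gamma(1)\ge\Phi(j)+\gamma(j)+1-j-\eps$. The plank $(W,L_j)$ therefore has the required property.
\end{proof}

\section{Proof for the Schr\"odinger equation}\label{schsec}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{weighted}] Up to linear changes of variables, $S$ is covered by finitely many graphs of the kind in Theorem~\ref{weighted}. Given $\nu$ with $c_\alpha(\nu)=1$, apply that theorem to $R^\alpha$ times the dilate of $\nu$ by $R$. By Cauchy--Schwarz,
\[ \int|Ef(Rz)|\,d\nu(z)\lesssim_\eps\|\nu\|^{1/2}R^{-\frac{n+\alpha}6+\eps}\|f\|_2, \]
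and (i) follows by duality. Part (ii) follows from (i), from \cite[Theorem~1.1]{H}, and from the standard fact that $\mathcal D_n(s)\le\alpha$ whenever $s>s_n^{\max}(\alpha)$ (see \cite{BBCR,LR}).

The reverse inequalities in (iii) are known. By \cite[Theorem~1.2]{Du}, $\beta(\alpha,\mathbb P^2)\le(\alpha+2)/3$ for $1<\alpha\le2$. By \cite{LPV}, $\mathcal D_2(s)\ge\alpha$ whenever $1<\alpha\le2$ and $s<(4-\alpha)/6$. The endpoints $\alpha=1$ and $s=1/2$ are covered by the first remark of the introduction.
\end{proof}

It remains to prove Theorem~\ref{weighted}. The case $\alpha=n/2$ follows from the cases $\alpha>n/2$. If $(2\alpha-n)/3\ge1$, the theorem follows from conservation of mass. Suppose then that it fails for some $\alpha>n/2$ with $(2\alpha-n)/3<1$. Since $n\ge2$, there are $\rho<\rho_1$ with
\begin{equation}\label{rho} \frac{2\alpha-n}3<\rho<\min\{1,\alpha-1\} \end{equation}
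such that the bound $CR^{\rho_1}\|f\|_2^2$ fails for every $C$. Fix $0<\eps<\rho$ with $3\rho>2\alpha-n+5\eps$.

Fix for now a large integer $N$. There are arbitrarily large powers of two $K$ such that, with $R=K^{2N}$, some admissible $\mu$ and $f$ satisfy
\[ \|f\|_2=1,\qquad\int_{B(0,R)}|Ef|^2\,d\mu\ge R^{\rho_1}. \]
Write $A\lessapprox B$ if $A\le K^{o(1)}B$ as $K\to\infty$, and $A\approx B$ if also $B\lessapprox A$.

For a dyadic cube $\tau\subseteq[0,1]^n$ of side $K^{-i}$ and centre $c_\tau$, put $u_\tau=E(f1_\tau)$ and $\theta(\tau)=-\nabla\phi(c_\tau)$. Consider the rescaling
\begin{equation}\label{parab} (x,t)\mapsto(K^{-i}(x-t\theta(\tau)),K^{-2i}t). \end{equation}
The preimages of the lattice unit cubes are the \emph{boxes of level $i$ belonging to $\tau$}. The preimages of the lattice cubes of side $K^2$ are the \emph{windows} of $\tau$. Boxes belonging to different cubes are regarded as distinct. The \emph{height} of a box $T$ belonging to $\tau$ is $\sup_T|u_\tau|$, which is at most $1$.

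The \emph{children} of $\tau$ are its dyadic subcubes of side $K^{-i-1}$. For a unit vector $v$, a \emph{$v$-strip} is the set of children whose centres project into one cell of a fixed grid of mesh $K^{-i-1}$ in $v^\perp$. It contains $O(K)$ children.

\begin{lemma}\label{step} Let $\mathcal A$ be a nonempty finite set of boxes of level $i$ and height at least $H$, where $H\ge K^{-O(1)}$. There are a set $\mathcal A^+$ of boxes of level $i+1$ and height at least $H_+\ge K^{-n-2}H$, numbers $A,B,M,D\ge1$, and a family of \emph{blocks} $(\mathcal S,\mathcal S^+)$ with the following properties.
\begin{enumerate}[(a)]
\item The sets $\mathcal S$ are disjoint subsets of $\mathcal A$, of size $\sim A$ and total size $\approx|\mathcal A|$. The sets $\mathcal S^+$ have size $\sim B$, their union is $\mathcal A^+$, and their overlap is $\lessapprox1$. In each block, the boxes of $\mathcal S$ belong to one cube $\tau$ and lie in one of its windows, and the boxes of $\mathcal S^+$ lie in a $K^{o(1)}$-dilate of that window.
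\item The boxes of $\mathcal S^+$ belong to a set $\Theta$ of $\sim M$ children of $\tau$, with $\sim B/M$ boxes for each. If $Z_v(\tau')$ is the number of elements of $\Theta$ in the $v$-strip of $\tau'$, then for every $v$,
\[ \sum_{\tau'\in\Theta}Z_v(\tau')^\eps\lessapprox MD^\eps. \]
\item Put $\sigma=AH^2/(BK^nH_+^2)$. The number of boxes of $\mathcal S$ with a given time interval is $\lessapprox K^{2\eps}A/\sigma$.
\item $H/H_+\lessapprox K^\eps M$, $D\lesssim K$, and if $i\ge2$ then
\[ (H/H_+)^2\lessapprox K^{1+3\eps}M^2D^{-1}\sigma^{-1/2}. \]
\end{enumerate}
\end{lemma}

\begin{proof} Fix $\tau$ and one of its windows, and apply \eqref{parab}. Up to a modulation, $u_\tau$ becomes an extension from the graph of a function $\phi_\tau$ over a unit cube. This function differs by $O(K^{-i})$ from a uniformly positive definite quadratic form. The boxes of level $i+1$ become tubes of width $K$ and length $K^2$. In each box of $\mathcal A$ in the window, mark a point where $|u_\tau|\ge H/2$.

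For each child $\tau'$, choose an $L^1$-normalised Schwartz function $\psi_{\tau'}$ adapted to its boxes, with $u_{\tau'}*\psi_{\tau'}=u_{\tau'}$. Its Fourier transform may be supported in the $O(K^{-2})$-neighbourhood of the graph over a fixed dilate of $\tau'$. For a box $T$ belonging to $\tau'$, put $g_T=(u_{\tau'}1_T)*\psi_{\tau'}$, so that $u_\tau=\sum_Tg_T$. The boxes outside a suitable $K^{o(1)}$-dilate of the window contribute $o(H)$ at the marked points. So do the boxes of height less than $K^{-n-1}H$. Discard both kinds. Sort the others by dyadic height, and then by the dyadic number of boxes of that height belonging to the same child. This gives $\lessapprox1$ classes.

Let $\Theta_0$ be the set of children in one class. Choose a subset $\Theta\subseteq\Theta_0$, a unit vector $v_0$ and an integer $D\ge1$, such that every $v_0$-strip contains $0$ or $D$ elements of $\Theta$ and $|\Theta|D^\eps$ is as large as possible. For any $v$ and dyadic $D'$, a competitor is obtained by taking the $v$-strips with between $D'$ and $2D'$ elements and keeping $D'$ elements from each. Doing this inside $\Theta_0$ shows that $|\Theta|\gtrapprox K^{-\eps}|\Theta_0|$. Doing it inside $\Theta$ shows that at most $2|\Theta|(D/D')^\eps$ elements have $D'\le Z_v<2D'$, which gives the inequality in (b). Remove $\Theta$ from $\Theta_0$ and repeat. Over all classes this produces $\lessapprox K^\eps$ pieces.

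For each piece let $\mathcal S^+$ be the corresponding set of boxes, and let $g=\sum_{T\in\mathcal S^+}g_T$. Assign each marked point to a piece for which $|g|\gtrapprox K^{-\eps}H$ at that point, and let $\mathcal S$ consist of the boxes so assigned. Do this for every $\tau$ and every window. Then pigeonhole so that the height $H_+$, $|\mathcal S|$, $|\mathcal S^+|$, $|\Theta|$ and $D$ are dyadically constant, keeping $\approx|\mathcal A|$ boxes of $\mathcal A$. The sets $\mathcal S^+$ from one window are disjoint, and each box is used by $\lessapprox1$ windows. This gives (a) and (b).

In a block, write $g=\sum_{\tau'\in\Theta}g_{\tau'}$. By Young's inequality,
\begin{equation}\label{lp} \|g_{\tau'}\|_q\lesssim H_+(K^{n+2}B/M)^{1/q}\qquad(1\le q\le\infty). \end{equation}
The case $q=\infty$ gives the first bound in (d). Since $\widehat g$ is supported within $O(K^{-2})$ of a graph, Plancherel's theorem and Cauchy--Schwarz give
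\[ \sup_t\|g(\cdot,t)\|_2^2\lesssim K^{-2}\|g\|_2^2\lesssim BK^nH_+^2. \]
As $\widehat g$ has bounded support, this also bounds the sum of $|g|^2$ over the marked points in one unit time interval. That proves (c).

Now let $i\ge2$. Near one $v_0$-strip write $\xi=\xi_0+\zeta v_0+\xi'$, where $|\xi'|\lesssim K^{-1}$ and $\xi'$ is orthogonal to $v_0$ with respect to the quadratic form. Then $\phi_\tau(\xi)$ equals $c\zeta^2$, with $c\sim1$, plus an affine function of $\xi$, plus $O(K^{-2})$. The decoupling theorem for the parabola \cite{BD} states that $\|\sum_JF_J\|_6\lessapprox(\sum_J\|F_J\|_6^2)^{1/2}$ when the $\widehat{F_J}$ are supported within $O(K^{-2})$ of the parabola over boundedly overlapping intervals $J$ of length $\sim K^{-1}$. By Fubini's theorem, the part of $g$ from one strip therefore has $L^6$ norm $\lessapprox D^{1/2}\max_{\tau'}\|g_{\tau'}\|_6$.

There are $\sim M/D$ strips, and their Fourier supports project into boundedly overlapping cubes in $v_0^\perp$. By interpolation between $L^2$ and $L^\infty$, $\|g\|_6^6$ is $\lesssim(M/D)^4$ times the sum of the sixth powers of the norms of these parts. With \eqref{lp}, this gives
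\[ A(K^{-\eps}H)^6\lessapprox\|g\|_6^6\lessapprox(M/D)^5D^3\,K^{n+2}(B/M)H_+^6, \]
which rearranges to the last bound in (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weighted}] By pigeonholing, there is a set $\mathcal A_0$ of boxes of level $0$ meeting $B(0,R)$, each of height at least $H_0$ and $\mu$-measure at least $\omega$, with
\[ \omega|\mathcal A_0|H_0^2\gtrapprox R^{\rho_1}. \]
Here $\omega\lesssim1$ and $H_0^2\gtrapprox R^{-\alpha}$. Apply Lemma~\ref{step} $N$ times. This gives sets $\mathcal A_i$, heights $H_i$, and parameters $A_i,B_i,M_i,D_i,\sigma_i$ for the passage from level $i$ to level $i+1$.

\medskip\noindent\emph{Step 1: choice of scale.} Counting blocks gives $|\mathcal A_i|/A_i\approx|\mathcal A_{i+1}|/B_i$. Hence $\sigma_i\approx\mathcal E_i/\mathcal E_{i+1}$, where $\mathcal E_i=|\mathcal A_i|H_i^2K^{ni}$. The boxes of $\mathcal A_N$ occupy $\lessapprox1$ time intervals of length $R$. So conservation of mass and the locally constant property give $\mathcal E_N\lessapprox\|f\|_2^2=1$. Thus $\omega\prod_{i<N}\sigma_i\gtrapprox R^{\rho_1}$.

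Choose $m\le N$ to maximise $\prod_{i<m}(\sigma_iK^{-2\rho})$. Then
\begin{equation}\label{scale}
\prod_{i\le l<m}\sigma_l\ge K^{2\rho(m-i)}\quad(0\le i\le m),\qquad\omega\prod_{i<m}\sigma_i\gtrapprox K^{2\rho m}R^{\rho_1-\rho}.
\end{equation}
A window has $K^2$ time intervals, so (c) implies $\sigma_i\lessapprox K^4$. Therefore $m\ge(\rho_1-\rho)N/3$ for large $K$.

Now let $N\to\infty$. For each $N$ take $K$ so large that every implicit factor above is at most $K^{1/N}$, and put $\delta=K^{-m}$. From here on $o(1)$ refers to this limit. Then $K=\delta^{-o(1)}$, and any product of $O(N)$ implicit factors is $\delta^{-o(1)}$. Write $[y]$ for the limit of $\log y/\log(1/\delta)$, passing to subsequences as needed. Unmarked products run over $0\le i<m$.

\medskip\noindent\emph{Step 2: a random point and line.} A \emph{chain} is a sequence $(T_0,\dots,T_m)$ such that, for each $i<m$, some block at level $i$ has $T_i\in\mathcal S$ and $T_{i+1}\in\mathcal S^+$. Let $\tau_i$ be the cube to which $T_i$ belongs. By (a), the time interval of $T_i$ is within $\lessapprox K^{2i}$ of that of $T_0$, and $T_0$ is within $K^{m+O(1)}$ of the axis of $T_m$.

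Every box of $\mathcal A_m$ ends $\delta^{o(1)}\prod A_i$ chains, and every box of $\mathcal A_0$ starts at most $\delta^{-o(1)}\prod B_i$ chains. Also $|\mathcal A_m|\prod A_i=\delta^{o(1)}|\mathcal A_0|\prod B_i$. Sort the chains by the lattice cube of side $\delta^{-2}$ containing the centre of $T_0$. Each $T_m$ occurs for at most $\delta^{-o(1)}$ cubes. By averaging, there is a cube whose set $\mathcal C$ of chains is nonempty and satisfies
\begin{equation}\label{count} [|\mathcal C|]=\Big[J_0\prod B_i\Big]=\Big[J_m\prod A_i\Big], \end{equation}
where $J_0$ and $J_m$ are the numbers of first and last boxes occurring in $\mathcal C$.

Choose a chain uniformly from $\mathcal C$. Translate the cube to the origin and dilate by $\delta^2$. Let $X=(x,t)$ be the image of the centre of $T_0$, and let $L=(p,\theta)$ be the image of the axis of $T_m$. Then $\theta=\theta(\tau_m)$ and $|x-p-t\theta|\le\delta^{1-o(1)}$, and $L$ determines $T_m$. By \eqref{count},
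\begin{equation}\label{ents} h(X)=[J_0],\qquad h(L)=[J_m],\qquad h(X)-h(L)=\Big[\prod(A_i/B_i)\Big]. \end{equation}

Fix $T_m$, and require $t$ to lie in a given interval of length $K^{-2(m-i)}$. For $l\ge i$ this leaves $\lessapprox1$ possible time intervals for $T_l$. So by (a) and (c), given $T_{l+1}$ there are $\lessapprox K^{2\eps}A_l/\sigma_l$ choices of $T_l$. For $l<i$ there are $\lessapprox A_l$ choices. By \eqref{scale} and \eqref{count}, the event in question has probability at most $\delta^{-o(1)}J_m^{-1}K^{-2(\rho-\eps)(m-i)}$. Hence
\[ h(t_w\mid L)\ge(\rho-\eps)w\qquad(0\le w\le1). \]
Apply Proposition~\ref{incidence} with $\rho-\eps$ in place of $\rho$ and $\eps/2$ in place of $\eps$. Extend the refinement to chains by keeping their conditional law given $(X,L)$. This gives $j_0\le j$ and a plank $W$ of shape $(j,1,\dots,1)$ with
\begin{equation}\label{applied} h(L\mid X)+h(W\mid X)\le h(L)-h(L_{j_0})-\rho(j-j_0)-(1-j)+2\eps. \end{equation}

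\medskip\noindent\emph{Step 3: lower bounds for the multiplicities.} Let $i_0=\lceil jm\rceil$. The claim is that
\begin{equation}\label{mult} h(L\mid X)\ge\Big[\prod M_i\Big],\qquad h(W\mid X)\ge\Big[\prod M_i\Big]-\Big[\prod_{i_0\le i<m}D_i\Big]. \end{equation}
Consider the following random walk. It starts at one of the $J_0$ first boxes, chosen uniformly. It moves from $T_i$ to a uniformly chosen box in the set $\mathcal S^+$ of its block, and it is killed if $T_i$ is in no block. By \eqref{count}, the law of the chain is at most $\delta^{-o(1)}$ times the law of the walk, even after refinement. By (b), step $i$ of the walk selects any given child with probability $\lesssim1/M_i$. Since $L$ fixes every $\tau_i$, the first inequality in \eqref{mult} follows.

For the second, refine so that the long direction $e_1$ of $W$ is within $K^{-1}$ of a fixed unit vector $e$. This is allowed because $K=\delta^{-o(1)}$. Let $v(\tau)$ be the unit vector in the direction of $(\nabla^2\phi(c_\tau))^{-1}e$, and put $Z_i=Z_{v(\tau_i)}(\tau_{i+1})$, computed in the block of $T_i$. By (b), the expectation of $\prod_{i_0\le i<m}(Z_i/D_i)^\eps$ is at most $\delta^{-o(1)}$ for the walk, and hence for the chain. By Markov's inequality and a further refinement,
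\begin{equation}\label{light} \prod_{i_0\le i<m}Z_i\le\delta^{-o(1)}\prod_{i_0\le i<m}D_i. \end{equation}

Fix a value of $W$. It confines $\theta$ to the $\delta^{1-o(1)}$-neighbourhood of a segment of length $\delta^{j-o(1)}$ in the direction $e_1$. The map $\nabla\phi$ is bi-Lipschitz, and on $\tau_i$ it is affine up to $O(K^{-2i})$. So the following holds for all but $o(m)$ values of $i$.
\begin{itemize}
\item If $i<i_0$, there are $O(1)$ possibilities for $\tau_{i+1}$.
\item If $i\ge i_0$, then given $\tau_i$, the cube $\tau_{i+1}$ lies in one of $O(1)$ prescribed $v(\tau_i)$-strips.
\end{itemize}
For step $i$ of the walk, the conditional expectation of $1/Z_i$ times the indicator of a prescribed strip is $\lesssim1/M_i$. Each exceptional step costs a factor $K^{O(1)}$. Thus, for the walk started at a given $T_0$, the expectation of $\prod_{i_0\le i<m}Z_i^{-1}$ on the event that $W$ takes the fixed value is at most $\delta^{-o(1)}\prod M_i^{-1}$. By \eqref{light}, each value of $(X,W)$ has probability at most
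\[ \delta^{-o(1)}J_0^{-1}\prod M_i^{-1}\prod_{i_0\le i<m}D_i. \]
This proves \eqref{mult}.

\medskip\noindent\emph{Step 4: conclusion.} Multiply the inequalities in (d), using the first for $i<\max\{i_0,2\}$ and the last for the remaining $i$. By \eqref{scale}, \eqref{mult} and \eqref{applied},
\begin{align*}
[H_0^2/H_m^2]&\le h(L\mid X)+h(W\mid X)+(1-\rho)(1-j)+3\eps\\
&\le h(L)-h(L_{j_0})-\rho(1-j_0)+5\eps.
\end{align*}
By \eqref{scale}, the definition of $\sigma_i$, and \eqref{ents},
\begin{align*}
2\rho\le\Big[\omega\prod\sigma_i\Big]&=[\omega]+h(X)-h(L)+[H_0^2/H_m^2]-n\\
&\le[\omega]+h(X)-h(L_{j_0})-\rho(1-j_0)-n+5\eps.
\end{align*}
Given $L_{j_0}$, the box $T_0$ lies in a tube of length $\sim\delta^{-2}$ and radius $\delta^{j_0-2-o(1)}$. Covering this tube by $O(\delta^{-j_0})$ balls shows that its $\mu$-measure is at most $\delta^{-j_0-\alpha(2-j_0)-o(1)}$. The boxes of $\mathcal A_0$ are disjoint and have measure at least $\omega$, so
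\[ [\omega]+h(X)-h(L_{j_0})\le j_0+\alpha(2-j_0). \]
Combining the last two displays and using \eqref{rho} gives
\[ 3\rho\le2\alpha-n-(\alpha-1-\rho)j_0+5\eps\le2\alpha-n+5\eps. \]
This contradicts the choice of $\eps$, and proves the theorem.
\end{proof}

\begin{remark} The exact decay rates for $n\ge3$ are not determined here. For example, when $n=3$ and $3/2<\alpha<3$, Theorem~\ref{main} and \cite{DZ,Du} give
\[ \max\Big\{\frac{\alpha+3}{3},\frac{3\alpha}{4}\Big\}\le\beta(\alpha,\mathbb P^3)\le\frac{2\alpha+3}{4}. \]
The argument above gains one factor of $\delta^\rho$, however many independent directions pass through a point. Closing the gap by this method appears to require a factor $\delta^{2\rho}$ when the directions are not coplanar, and no such incidence estimate is proved here.
\end{remark}

\end{document}
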